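\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Zd}{\mathbb{Z}^d}
\newcommand{\pc}{p_{\mathrm c}}
\newcommand{\dc}{d_{\mathrm c}}
\newcommand{\ba}{\bar\alpha}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}

\title{Critical two-point functions for long-range models\\ without a spread-out parameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study self-avoiding walk, percolation and the Ising model on $\Zd$ with couplings $D(x)\asymp|x|^{-d-\alpha}$. Chen and Sakai proved that, above the upper-critical dimension $\dc$, the critical two-point function is asymptotic to a multiple of the random-walk Green's function, provided that $D$ is sufficiently spread out and obeys certain heat-kernel bounds. We remove both hypotheses for all $\alpha\le2$ and all $d>\dc$. For $\alpha>2$ and $d>\dc$, we show that the asymptotic formula is equivalent to the bubble condition (the triangle condition for percolation). We obtain it unconditionally when $d>2\alpha$ ($d>3\alpha$ for percolation), when $d$ exceeds an absolute constant, and for reflection-positive Ising models in every dimension $d>4$. The lace expansion is not used.
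\end{abstract}

\section{Introduction}

Above the upper-critical dimension, the critical two-point function of a lattice model is expected to behave at large distances like a multiple of the Green's function of the underlying random walk. For self-avoiding walk, percolation and the Ising model with power-law couplings, Chen and Sakai \cite{CS15,CS19} proved such a formula by the lace expansion. They found that, when the couplings have infinite variance, the multiple is simply the reciprocal of the critical point.

The lace expansion needs a small parameter. For this reason, the existing proofs of the formula assume that the couplings are spread out over a large length $L$, which leaves out the most natural example, a pure power law. Methods that need no small parameter are available for long-range percolation and for reflection-positive Ising models. To our knowledge, they have so far determined the pointwise behavior of the two-point function only up to constants.

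The goal of this paper is to derive the asymptotic formula, with its constant and an error term, without a small parameter. A power-law coupling carries such a parameter within itself, since its bonds of length at least $r$ form a spread-out coupling with $L=r$. We keep the short bonds exactly as they are, and we reach the critical point by switching on the long ones.

\subsection{Models and known results}

A function on $\Zd$ is \emph{$\Zd$-symmetric} if it is invariant under permutations and sign changes of the coordinates. A \emph{coupling} is a summable $\Zd$-symmetric function $J\ge0$ with $J(o)=0$. For self-avoiding walk (SAW), the two-point function is
\[
G_J(x)=\sum_{\omega:o\to x}\ \prod_{j=1}^{|\omega|}J(\omega_j-\omega_{j-1}),
\]
where the sum is over self-avoiding paths. For percolation, each bond $\{u,v\}$ is occupied independently with probability $1-e^{-J(v-u)}$, and $G_J(x)=\mathbb P(o\lr x)$. For the Ising model, $G_J(x)$ is the limit as $\Lambda\uparrow\Zd$ of $\langle\varphi_o\varphi_x\rangle_\Lambda$, where $\varphi\in\{\pm1\}^\Lambda$ has weight $\exp\sum_{\{u,v\}\subset\Lambda}J(v-u)\varphi_u\varphi_v$. In each case $G_J$ is the supremum of its finite-volume versions, which are continuous and nondecreasing in $J$. Hence $G_{J'}\uparrow G_J$ as $J'\uparrow J$. The susceptibility is $\chi_J\equiv\sum_xG_J(x)$.

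It is customary to fix a probability distribution $D$ with $D(x)\asymp|x|^{-d-\alpha}$ and to parametrize the coupling by $p\ge0$ through
\begin{equation}\label{param}
pD(x)=\begin{cases}J(x)&[\text{SAW}],\\ 1-e^{-J(x)}&[\text{percolation}],\\ \tanh J(x)&[\text{Ising}],\end{cases}\qquad x\ne o.
\end{equation}
We then write $G_p$ and $\chi_p$, and let $\pc\equiv\sup\{p:\chi_p<\infty\}$. It is classical that $\chi_{\pc}=\infty$, and that the coupling at $\pc$ is finite if $d\ge2$ or $\alpha<1$ (see \cite{ACCN,NS} for $d=1$). This coupling is therefore \emph{critical}, in the sense that
\begin{equation}\label{critical}
\chi_J=\infty,\qquad \chi_{\theta J}<\infty\quad[0\le\theta<1].
\end{equation}
We use no other property of $\pc$. For the Ising model, one may thus also fix a pair potential, vary the temperature, and read off $\pc$ and $D$ from \eqref{param} at the critical temperature.

Let
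\[
\ba=\alpha\wedge2,\qquad q=\begin{cases}2&[\text{SAW and Ising}],\\3&[\text{percolation}],\end{cases}\qquad \dc=q\ba .
\]
The bubble condition ($q=2$) and the triangle condition ($q=3$) read
\begin{equation}\label{diagram}
G_{\pc}^{*q}(o)<\infty,
\end{equation}
where $*$ denotes convolution. They imply mean-field behavior, for example $\chi_p\asymp(\pc-p)^{-1}$ \cite{A82,AN,BFF,BA}. Let $S_1=\sum_{j\ge0}D^{*j}$ be the random-walk Green's function, and let $\hat D(k)=\sum_xe^{ik\cdot x}D(x)$.

Suppose that $\alpha\ne2$ and that, for some $v_\alpha,\zeta>0$,
\begin{equation}\label{Dhat}
1-\hat D(k)=v_\alpha|k|^{\ba}\bigl(1+O(|k|^\zeta)\bigr).
\end{equation}
For $\alpha>2$ this is automatic, with $v_\alpha=\sigma^2/(2d)$ and $\sigma^2\equiv\sum_x|x|^2D(x)$. The main theorem of \cite{CS15} states that, for $d>\dc$, there are $A,\mu>0$ such that
\begin{equation}\label{CS}
G_{\pc}(x)=\frac{\gamma_\alpha/v_\alpha}{A|x|^{d-\ba}}+O(|x|^{\ba-d-\mu}),\qquad
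\gamma_\alpha\equiv\frac{\Gamma((d-\ba)/2)}{2^{\ba}\pi^{d/2}\Gamma(\ba/2)},
\end{equation}
with $A=\pc$ for $\alpha<2$. It requires $L\gg1$ and a bound on the discrete second derivative of $D^{*j}$. The case $\alpha=2$, $d\ge\dc$, is treated in \cite{CS19}. Liu \cite{Liu} dispensed with the derivative bound in a range of $\alpha$ that includes $\alpha\le2$, by identifying $G_p$ with a multiple of a random-walk Green's function; for larger $\alpha$, see \cite{LS}. All of these results need $L\gg1$, as does the proof of \eqref{diagram} in \cite{HHS}.

Without a small parameter, Hutchcroft proved $G_{\pc}(x)\asymp|x|^{\alpha-d}$ for percolation when $\alpha<1$ \cite{H24} and, for regular radial kernels, when $\alpha<2$ and $d\ge3\alpha$ \cite{HI,HII}. For $d>3\alpha$ he also obtained the volume tail and the scaling limit of the clusters \cite{HI}. For the Ising model with reflection-positive $J$, such as a multiple of $|x|^{-d-\alpha}$ or $\|x\|_1^{-d-\alpha}$, one has the infrared bound \cite{FILS,AF,Panis}
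\begin{equation}\label{IR}
0\le\hat G_{\theta J}(k)\le\frac{C}{\hat J(0)-\hat J(k)}\qquad[\tfrac12\le\theta<1].
\end{equation}

\subsection{Main result}

Our only assumption on $D$ is the following. The implied constants are arbitrary.

\begin{assumption}\label{ass}
The distribution $D$ is $\Zd$-symmetric, and $D(x)\asymp|x|^{-d-\alpha}$ for all $x\ne o$.
\end{assumption}

Let $J$ be the coupling at $\pc$. For $r>0$, we define the truncated coupling
\begin{equation}\label{trunc}
J_r(x)=\bigl(J(x)-r^{-d-\alpha}\bigr)\vee0 .
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $d_0$ for which the following holds. Let $\alpha>0$ and $d>\dc$, let $D$ satisfy Assumption~\ref{ass}, and consider SAW, percolation or the Ising model. Suppose that one of these conditions is met:
\begin{itemize}
\item[(i)] $d>q\alpha$, which is always the case for $\alpha\le2$;
\item[(ii)] $d\ge d_0$;
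\item[(iii)] the model is the Ising model and $J$ is reflection positive;
\item[(iv)] the bubble or triangle condition \eqref{diagram} holds.
\end{itemize}
Then there is a $\mu>0$ such that, as $|x|\to\infty$,
\begin{equation}\label{mainasy}
G_{\pc}(x)=\frac{S_1(x)}{A}+\frac{O(1)}{|x|^{d-\ba}}\times
\begin{cases}|x|^{-\mu}&[\alpha\ne2],\\ (\log|x|)^{-1-\mu}&[\alpha=2],\end{cases}
\end{equation}
where $A\in(0,\infty)$ is given by
\begin{equation}\label{A}
A=\pc\quad[\alpha\le2],\qquad
A=\lim_{r\to\infty}\frac{\sum_x|x|^2G_{J_r}(x)}{\sigma^2\chi_{J_r}^2}\quad[\alpha>2].
\end{equation}
In particular, \eqref{CS} holds if $\alpha>2$, or if $\alpha<2$ and $D$ satisfies \eqref{Dhat}. For $\alpha=2$,
\[
G_{\pc}(x)=\frac{2d\gamma_2\,\bigl(1+O((\log|x|)^{-\mu})\bigr)}{\pc\,|x|^{d-2}\sum_{|y|\le|x|}|y|^2D(y)} .
\]
\end{theorem}

\begin{remark}
(a) The error in \eqref{mainasy} is always of lower order than the main term. For $\alpha<2$, this is because $S_1(x)\asymp|x|^{\alpha-d}$ under Assumption~\ref{ass} \cite{BL}. Since \eqref{mainasy} implies \eqref{diagram} for $d>\dc$, condition (iv) is necessary as well as sufficient. For the same reason, each of (i)--(iii) implies mean-field behavior.

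(b) The formula is now known for every $d>\dc$ and every $D$ when $\alpha\le2$. It is known for every $\alpha>0$ and every $d>\dc$ for the Ising model with pair potential $|x|^{-d-\alpha}$. The spread-out models of \cite{HHS} are covered by (iv), with no heat-kernel assumption. Unlike \cite{CS15}, we do not follow the dependence of the error on $L$.

(c) One expects that none of (i)--(iv) is needed, but we have not proved this. The case left open is $\dc<d<d_0$ with $\alpha\ge d/q$, outside (iii). It involves finitely many dimensions, and there the theorem reduces the question to \eqref{diagram}. This range contains arbitrarily weak perturbations of nearest-neighbor percolation in dimensions $7\le d\le10$, where the triangle condition is an open problem (see \cite{BR}). We have not computed $d_0$, and we do not treat $d=\dc$.

(d) The truncation \eqref{trunc}, and the idea of following the susceptibility and the spatial moments as functions of $r$, are due to Hutchcroft \cite{HI}. For percolation and his class of kernels, he proved Proposition~\ref{prop:chi} (up to the constant) and the asymptotics of the moments, and he pointed out that the bound on the susceptibility extends to other models. Duminil-Copin, Markar, Panis and Slade \cite{DMPS} compare the model at one parameter with a random walk built from the two-point function at a smaller parameter. For finite-range models with a small parameter, they obtain $G_{\pc}(x)=O(|x|^{2-d+\epsilon})$. Blanc-Renaudie \cite{BR} uses a Markov chain and a local limit theorem between widely separated parameters. He shows that, for finite-range percolation, the asymptotic formula is equivalent to a pointwise bound at one parameter close enough to $\pc$. Section~\ref{sec:asy} shares this general scheme. Here an ordinary random walk suffices, because the pieces joined by a long bond are almost independent.
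\end{remark}

\subsection{Notation and organization}

We write $\delta_o$ for the indicator of the origin, $\langle x\rangle=|x|\vee1$, and $\int\dd k$ for $\int_{[-\pi,\pi]^d}\dd^dk/(2\pi)^d$. Except in the Appendix, the positive constants $c$ and $C$ may depend on $d$, $\alpha$ and $D$. For a summable $\Zd$-symmetric function $W$, let
\[
\Phi_W(k)=\hat W(0)-\hat W(k).
\]
If $W\ge0$, then $P^W_u$ is the law at time $u$ of the continuous-time walk with jump rates $W$, so that $\hat P_u^W=e^{-u\Phi_W}$. We set $S^W=\int_0^\infty P_u^W\dd u$; thus $S_1=S^D$. We call $W$ an \emph{$\alpha$-kernel} if it is $\Zd$-symmetric and $W(x)\asymp|x|^{-d-\alpha}$ for $x\ne o$. The critical coupling $J$ is an $\alpha$-kernel.

In Section~\ref{sec:prelim}, we collect estimates for random walks and two basic inequalities for $G_J$. In Section~\ref{sec:proof}, we prove Theorem~\ref{main} under (i) or (iv) and deduce the other cases. The Appendix shows that (ii) implies (iv).

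\section{Preliminaries}\label{sec:prelim}

\subsection{Asymptotics of $S^W$}

For an $\alpha$-kernel $W$, we have $\Phi_W(k)\asymp|k|^{\ba}$ if $\alpha\ne2$, and $\Phi_W(k)\ge c|k|^2$ if $\alpha=2$. We also recall that, for $|x|\ge2$,
\begin{equation}\label{HK}
P_u^W(x)\le\frac{Cu}{|x|^{d+\ba}}\times\begin{cases}1&[\alpha\ne2],\\ \log|x|&[\alpha=2].\end{cases}
\end{equation}
This is the Poissonized form of \cite[(1.21)]{CS15}; see \cite[Lemma~2.2]{Liu} for general $\alpha$-kernels. The next proposition is proved by the time-splitting argument of \cite[Section~2.1]{CS15}.

\begin{proposition}\label{prop:RW}
Let $d>\ba$, and let $W$ and $W'$ be $\alpha$-kernels. Each of the following holds for some $\mu>0$.

\textup{(i)} Let $\alpha\ne2$ and $\zeta>0$. If $\Phi_W=\Phi_{W'}(1+O(|k|^\zeta))$, then $S^W(x)=S^{W'}(x)+O(|x|^{\ba-d-\mu})$. If $\Phi_W=v|k|^{\ba}(1+O(|k|^\zeta))$, then $S^W(x)=(\gamma_\alpha/v)|x|^{\ba-d}+O(|x|^{\ba-d-\mu})$.

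\textup{(ii)} Let $\alpha=2$ and $\sigma_W^2(n)\equiv\sum_{|y|\le n}|y|^2W(y)\asymp\log n$. Then
\[
S^W(x)=\frac{2d\gamma_2}{\sigma_W^2(|x|)\,|x|^{d-2}}\bigl(1+O((\log|x|)^{-\mu})\bigr).
\]
\end{proposition}

\begin{proof}
Let $n=|x|$.

(i) Let $P'_u$ be either $P_u^{W'}$ or the density on $\mathbb R^d$ with Fourier transform $e^{-uv|k|^{\ba}}$. The latter also obeys \eqref{HK}, and its integral over $u$ is $(\gamma_\alpha/v)n^{\ba-d}$. On $[-\pi,\pi]^d$, the Fourier transforms of $P^W_u$ and $P_u'$ differ by at most $Cu|k|^{\ba+\zeta}e^{-cu|k|^{\ba}}$. Hence $|P_u^W(x)-P'_u(x)|\le Cu^{-(d+\zeta)/\ba}$ for $u\ge1$. We use this bound for $u\ge T$ and \eqref{HK} for $u\le T$, and get
\[
\int_0^\infty|P_u^W(x)-P_u'(x)|\,\dd u\le CT^2n^{-d-\ba}+CT^{1-(d+\zeta)/\ba}.
\]
The claim follows by taking $T=n^{\ba(1-\eta)}$ with $\eta>0$ small.

(ii) Let $\ell=\log n$ and $T=n^2\ell^{-1-1/d}$. Let $P'_u$ be the Gaussian density with Fourier transform $e^{-u\Phi'}$, where $\Phi'(k)=\sigma_W^2(n)|k|^2/(2d)$. Its integral over $u$ is the claimed main term, and it obeys \eqref{HK}. The times $u\le T$ therefore contribute $O(n^{2-d}\ell^{-1-2/d})$.

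For $u\ge T$, the frequencies $|k|>n^{-1/2}$ contribute less than any power of $n$. Splitting the sum that defines $\Phi_W$ at $|y|=1/|k|$ gives $\Phi_W(k)=\sigma_W^2(1/|k|)|k|^2/(2d)+O(|k|^2)$. For $|k|\le n^{-1/2}$, it follows that $\Phi_W\wedge\Phi'\ge c\ell|k|^2$ and $|\Phi_W-\Phi'|\le C|k|^2(1+|\log(n|k|)|)$. The remaining difference is thus at most
\[
C\int\dd k\,\Bigl(n|k|+\frac1{n|k|}\Bigr)^{1/2}\frac{e^{-cT\ell|k|^2}}{\ell^2|k|^2}\le Cn^{2-d}\ell^{-3/2}.\qedhere
\]
\end{proof}

We will also meet walks whose jump rates are not $\alpha$-kernels. For these we use the following standard bound.

\begin{lemma}\label{lem:jump}
Let $\nu\ge0$ be summable and $\Zd$-symmetric. For all $R,u>0$,
\[
P_u^\nu(x)\le u\sup_{|y|>R}\nu(y)+\exp\Bigl(-\frac{\|x\|_\infty}R+u\sum_y\Bigl(1\wedge\frac{|y|}R\Bigr)^2\nu(y)\Bigr).
\]
\end{lemma}

\begin{proof}
Let $\lambda$ be the total rate of jumps longer than $R$. Such a jump occurs with probability at most $u\lambda$. Given that it does, and given all jumps except the first long one, the walk ends at $x$ with probability at most $\sup_{|y|>R}\nu(y)/\lambda$. This gives the first term. The second is the exponential Markov inequality for one coordinate of the sum of the short jumps, with $\cosh z-1\le z^2$ for $|z|\le1$.
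\end{proof}

\subsection{Basic properties of $G_J$}

In this subsection, $(J_r)_{s\le r\le t}$ is any \emph{path} of couplings. By this we mean that $J_r=J_s+\int_s^r\dot J_u\dd u$, where the $\dot J_u$ are couplings with $\|\dot J_u\|_1$ bounded, and that $\chi_{J_t}<\infty$. We write $G_r=G_{J_r}$ and $\chi_r=\chi_{J_r}$, and define
\begin{equation}\label{Pi}
\Pi_r(y)=(G_r*\dot J_r*G_r)(y)\times\begin{cases}\delta_o(y)&[\text{SAW and Ising}],\\ G_r(y)&[\text{percolation}].\end{cases}
\end{equation}
Then $\|\Pi_r\|_1=(G_r^{*q}*\dot J_r)(o)\le\chi_r^q\|\dot J_r\|_\infty$. The first lemma is classical \cite{A82,AN,BFF}, and we give it in a form close to that of \cite{DMPS}.

\begin{lemma}\label{lem:diff}
Each $G_r(x)$ is Lipschitz in $r$, as is $\chi_r$. For almost every $r$,
\[
\dot G_r=G_r*\dot J_r*G_r-E_r,\qquad 0\le E_r\le(G_r*\dot J_r*G_r)\wedge(G_r*\Pi_r*G_r).
\]
\end{lemma}

\begin{proof}
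We first work in a finite volume, where $\dot G\ge0$ by monotonicity.

For SAW, $\dot G(o,x)$ is the sum over $u,v$ of $\dot J(v-u)$ times the weight of disjoint pairs of self-avoiding paths $o\to u$ and $v\to x$. Without the disjointness, that weight is $G(o,u)G(v,x)$. The intersecting pairs have weight at most $\sum_zG(o,z)G(z,u)G(v,z)G(z,x)$.

For the Ising model,
\[
\dot G(o,x)=\sum_{u,v}\dot J(v-u)\bigl[G(o,u)G(v,x)+\tfrac12U_4(o,x,u,v)\bigr],
\]
where $U_4$ is the fourth cumulant of the spins. The Lebowitz inequality \cite{Leb} and the tree-diagram bound \cite{A82} state that
\[
0\le-U_4(o,x,u,v)\le2\sum_zG(o,z)G(z,u)G(v,z)G(z,x).
\]

For percolation, let $\mathcal C$ be the cluster of $o$. Russo's formula and conditioning on $\mathcal C$ give
\[
\dot G(o,x)=\sum_{u,v}\dot J(v-u)\,\mathbb E\bigl[\mathbf 1_{\{u\in\mathcal C\}}G^{\mathcal C}(v,x)\bigr],
\]
where $G^{\mathcal C}$ is the two-point function in the complement of $\mathcal C$. By the BK inequality,
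\[
0\le G(v,x)-G^{\mathcal C}(v,x)\le\sum_{z\in\mathcal C}G(v,z)G(z,x),\qquad
\mathbb P(u,z\in\mathcal C)\le\sum_yG(o,y)G(y,u)G(y,z).
\]

In each case, the error term is at most the infinite-volume quantity $(G*\Pi*G)(x)$. We integrate the inequalities over an arbitrary interval of $r$ and let the volume increase to $\Zd$. The lemma follows by monotone convergence.
\end{proof}

The second lemma integrates the first. It places $G_t$ just below a random-walk two-point function built from $G_s$.

\begin{lemma}\label{lem:sandwich}
Let $K=J_t-J_s$ and suppose that $\chi_s\|K\|_1<1$. Let $\bar G=\sum_{j\ge0}G_s*(K*G_s)^{*j}$ and $\Pi=\int_s^t\Pi_r\dd r$. Then
\[
\bar G-\bar G*\Pi*\bar G\le G_t\le\bar G .
\]
\end{lemma}

\begin{proof}
Define $\bar G_r$ in the same way, with $J_r-J_s$ in place of $K$. In the commutative convolution algebra $\ell^1(\Zd)$, we have $\frac{\dd}{\dd r}\bar G_r=\dot J_r*\bar G_r*\bar G_r$. Hence $\bar G_t=\bar G_r*\exp_*(\int_r^t\dot J_u*\bar G_u\,\dd u)$, where $\exp_*$ is the convolution exponential. The difference $F_r=\bar G_r-G_r$ solves $\dot F_r=\dot J_r*(\bar G_r+G_r)*F_r+E_r$ with $F_s=0$. Therefore
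\[
F_t=\int_s^tE_r*\exp_*\Bigl(\int_r^t\dot J_u*(\bar G_u+G_u)\,\dd u\Bigr)\dd r\ge0,
\]
and likewise $G_r\le\bar G_r$ for every $r$. Replacing $G_u$ by $\bar G_u$ and $E_r$ by $\bar G_r*\Pi_r*\bar G_r$ in the last display gives $F_t\le\bar G_t*\Pi*\bar G_t$.
\end{proof}

If $K$ has finite range and $G_s$ has finite moments of all orders, then so does $\bar G$. Applying this finitely many times, starting from the zero coupling, shows that $G_J$ has finite moments of all orders whenever $J$ has finite range and $\chi_J<\infty$.

\section{Proof of the main result}\label{sec:proof}

In this section, $J$ is the critical coupling and $J_r$ is the truncation \eqref{trunc}. All statements concern sufficiently large $r$, and derivatives exist almost everywhere. In Sections~\ref{sec:chi}--\ref{sec:poly}, we show that the error term in Lemma~\ref{lem:diff} is polynomially small in $r$ and that $G_r$ is spread evenly over its natural length scale. In Section~\ref{sec:asy}, we convert this information into pointwise asymptotics.

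\subsection{Bounds on the susceptibility}\label{sec:chi}

The coupling $J_r$ has finite range, and $J_r\le\theta J$ for some $\theta=\theta(r)<1$. By \eqref{critical}, $\chi_r<\infty$ and $\chi_r\uparrow\infty$. We have $\dot J_r=w_rU_r$, where $U_r$ is the uniform distribution on $\{x:J(x)>r^{-d-\alpha}\}$. This set lies between $\{0<|x|\le cr\}$ and $\{|x|\le Cr\}$. Hence
\[
w_r\asymp r^{-1-\alpha},\qquad \kappa_r\equiv\|J-J_r\|_1=\int_r^\infty w_u\dd u\asymp r^{-\alpha}.
\]
Let
\[
g_r=\frac{G_r}{\chi_r},\qquad e_r=\frac{E_r}{w_r\chi_r^2},\qquad \eps_r=(G_r^{*q}*U_r)(o),\qquad \partial=\frac1{w_r\chi_r}\frac{\dd}{\dd r}.
\]
Then $\|\Pi_r\|_1=w_r\eps_r$. Omitting the subscript $r$, we can restate Lemma~\ref{lem:diff} as
\begin{equation}\label{flow}
\partial\chi=(1-\|e\|_1)\chi,\qquad \partial g=g*U*g-(1-\|e\|_1)g-e,
\end{equation}
where $0\le e\le g*U*g$ and $\|e\|_1\le\eps$. The first equation integrates to
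\begin{equation}\label{chiint}
\frac1{\chi_r}=\int_r^\infty w_u(1-\|e_u\|_1)\,\dd u .
\end{equation}
The following proposition provides the small parameter in case (i).

\begin{proposition}\label{prop:chi}
If $d>q\alpha$, then $\chi_r\le4/\kappa_r$, and hence $\eps_r=O(r^{q\alpha-d})$.
\end{proposition}

\begin{proof}
Suppose that $\chi_r>4/\kappa_r$. By continuity, there is a $\theta<1$ such that $J^{(0)}\equiv\theta J_r$ has susceptibility $4/\kappa_r$. Let $r_j=2^jr$ and $K_j=J_{r_{j+1}}-J_{r_j}$. Then
\[
\|K_j\|_1=\kappa_{r_j}-\kappa_{r_{j+1}}\asymp r_j^{-\alpha},\qquad\|K_j\|_\infty\le r_j^{-d-\alpha}.
\]
We construct couplings $J^{(j+1)}=J^{(j)}+\lambda_jK_j$, with $\lambda_j\in[0,\frac12]$, such that $J^{(j)}$ has susceptibility $4/\kappa_{r_j}$. Since $J=J_r+\sum_jK_j$, every coupling of this form is at most $(\theta\vee\frac12)J$. By \eqref{critical}, their susceptibilities are uniformly bounded.

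Given $J^{(j)}$, consider the path $J^{(j)}+\lambda K_j$ for $0\le\lambda\le\frac12$. As long as its susceptibility $\chi$ is at most $4/\kappa_{r_{j+1}}$, Lemma~\ref{lem:diff} gives
\[
-\frac{\dd}{\dd\lambda}\frac1\chi\ge\|K_j\|_1-\chi^q\|K_j\|_\infty\ge(1-Cr_j^{q\alpha-d})\|K_j\|_1\ge\tfrac12\|K_j\|_1 .
\]
So $1/\chi$ decreases by $\frac14\|K_j\|_1$, from $\kappa_{r_j}/4$ to $\kappa_{r_{j+1}}/4$, before $\lambda$ exceeds $\frac12$. This defines $\lambda_j$. But $4/\kappa_{r_j}\to\infty$, which contradicts the uniform bound. The second claim follows from $\eps_r\le\chi_r^q\|U_r\|_\infty$.
\end{proof}

In case (iv), we know at first only that $\eps_r\to0$. Indeed, $\eps_r\le(G_{\pc}^{*q}*U_r)(o)$, and \eqref{diagram} implies that $G_{\pc}^{*q}(x)\to0$ as $|x|\to\infty$. This is elementary for $q=2$, and it is \cite[Lemma~2.1]{BA} for percolation.

\subsection{Bounds on $g_r$ assuming $\eps_r\to0$}\label{sec:spread}

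If $\eps_r\to0$, then $\chi_r\sim1/\kappa_r\asymp r^\alpha$ by \eqref{chiint}, and so $\partial r\asymp r$. Let
\[
\xi_r^2=\sum_xx_1^2g_r(x),\qquad\Sigma_r=\frac{\xi_r^2}{\chi_r},\qquad V_r=\sum_xx_1^2J_r(x).
\]
We show that $\xi_r$ is the only length scale of $g_r$.

\begin{proposition}\label{prop:spread}
Suppose that $\eps_r\to0$.

\textup{(i)} The length $\xi_r$ is increasing, $\xi_r\ge cr$, and $\sum_x|x|^jg_r(x)\le C_j\xi_r^j$ for every $j$. Moreover,
\begin{equation}\label{Sigma}
\dot\Sigma_r=\dot V_r+O(\sqrt{\eps_r}/r)\,\Sigma_r,\qquad
\hat g_r(k)=1-\tfrac12\xi_r^2|k|^2+O(\xi_r^4|k|^4).
\end{equation}

\textup{(ii)} Let $c_1>0$ be sufficiently small. There is a $c_2>0$ such that $|\hat g_r(k)|\le1-c_2$ whenever $\xi_r|k|\ge c_1$. For every $\eta>0$, there is a $Q>1$ such that, for large $r$, $|\hat g_r(k)|\le\eta$ whenever $\xi_{r/Q}|k|\ge c_1$.
\end{proposition}

\begin{proof}
(i) For even $i$, let $M_i=\sum_xx_1^ig(x)$ and $u_i=\sum_xx_1^iU(x)\asymp r^i$. Fix $c_0\in(0,1)$ with $\partial r\ge c_0r$, and fix any integer $j\ge4/c_0$. Let
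\[
Z=M_2+r^2,\qquad\Xi=(M_{2j}+r^{2j})^{1/(2j)},\qquad z=Z/\Xi^2 .
\]
We claim that $z$ is bounded away from zero.

By the Schwarz inequality and the bounds on $e$,
\[
\sum_xx_1^2e(x)\le\sqrt\eps\,\Bigl(\sum_xx_1^4(g*U*g)(x)\Bigr)^{1/2}\le C\sqrt\eps\,\Xi^2 .
\]
Therefore \eqref{flow} gives
\begin{equation}\label{M2}
\partial M_2=M_2+u_2+O(\sqrt\eps\,\Xi^2),\qquad\partial Z\ge c_0Z-C\sqrt\eps\,\Xi^2 .
\end{equation}
To bound $\partial M_{2j}$ from above, we drop $-e$ from \eqref{flow} and expand the $2j$th moment of $g*U*g$. Odd moments vanish. Apart from $2M_{2j}$, each term is a multiple of either $M_iM_{i'}u_{i''}$ with $i''\ge2$, or $M_iM_{2j-i}$ with $2\le i\le2j-2$. The former is $O(r^2\Xi^{2j-2})$. The latter is at most $M_2M_{2j-2}$, by log-convexity of moments. Hence $\partial(\Xi^{2j})\le2\Xi^{2j}+O(Z\Xi^{2j-2})$, that is,
\[
\partial\log\Xi\le1/j+C_j'z .
\]
Let $z_0=c_0/(8C'_j)$. Wherever $z\le z_0$, we obtain
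\[
\partial\log\Xi\le\tfrac38c_0,\qquad\partial z\ge\tfrac14c_0z-C\sqrt\eps .
\]
The first inequality cannot hold for all large $r$, because $\Xi\ge r$ and $\partial\log r\ge c_0$. So $z>z_0$ for arbitrarily large $r$. By the second inequality, $z$ cannot return below $z_0$ once $\eps$ is small. This proves the claim.

We now have $\Xi^2\le CZ$, so \eqref{M2} gives $\partial M_2\ge cr^2$. Thus $M_2$ is increasing and $M_2\ge cr^2$. It follows that $M_{2j}\le C_j\xi^{2j}$, for arbitrarily large $j$. The moment bounds and the expansion of $\hat g$ follow by symmetry. Finally, \eqref{M2} becomes $\partial M_2=(1+O(\sqrt\eps))M_2+u_2$. Together with \eqref{flow}, this yields $\partial\Sigma=u_2/\chi+O(\sqrt\eps)\Sigma$. Multiplying by $w\chi\asymp1/r$ gives the first equation in \eqref{Sigma}.

(ii) Fix $k\ne0$ and let $y_r=|\hat g_r(k)|$. By \eqref{flow},
\begin{equation}\label{y}
\partial y\le|\hat U(k)|\,y^2-y+2\eps .
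\end{equation}
Let $c_2=c_1^2/8$. By \eqref{Sigma}, $\xi_r|k|=c_1$ implies $y_r\le1-2c_2$. Choose $r_1$ so large that $\eps_r<c_2/4$ for $r\ge r_1$, and let $k_0=c_1/\xi_{r_1}$.

If $|k|\le k_0$, then $\xi_s|k|=c_1$ for some $s\ge r_1$. By \eqref{y}, $\partial y<0$ whenever $y\in[1-2c_2,1-c_2]$. Hence $y_r\le1-c_2$ for all $r\ge s$, and so $\partial y\le-c_2y+2\eps$ for $r\ge s$.

If $|k|>k_0$, we use that $U_r$ dominates a fixed multiple of the uniform distribution on a punctured cube of side $\asymp r$. The Fourier transform of the latter tends to zero uniformly in $|k|>k_0$. Hence $|\hat U_r(k)|\le1-c$, and $\partial y\le-cy+2\eps$, for all large $r$.

In both cases, if $\xi_{r/Q}|k|\ge c_1$ and $r/Q$ is large, then $\partial y\le-cy+2\eps$ on $[r/Q,r]$. Consequently,
\[
y_r\le Q^{-c}+C\sup_{u\ge r/Q}\eps_u .
\]
This proves the second assertion. With $\eta=\frac12$, it also proves the first assertion for $|k|>k_0$.
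\end{proof}

\subsection{Polynomial decay of $\eps_r$}\label{sec:poly}

We next show that the convergence $\eps_r\to0$ in case (iv) improves itself. Only $\alpha>2$ needs to be considered, since otherwise case (i) applies.

\begin{proposition}\label{prop:poly}
Let $\alpha>2$ and $d>2q$, and assume \eqref{diagram}. Then $\eps_r=O(r^{-d/(5q+1)})$.
\end{proposition}

\begin{proof}
Proposition~\ref{prop:spread} applies. By \eqref{Sigma}, $\Sigma_r\ge r^{-o(1)}$, so $\xi_r^2\ge\chi_r^{1-o(1)}$. Let $Y_r=G_r^{*4}(o)=\int\dd k\,\hat G_r^4$. Since $E\ge0$, we have $\dot Y\le4w(G^{*5}*U)(o)\le4w\int\dd k\,|\hat G|^5$. By Proposition~\ref{prop:spread}(ii) with $\eta=1/100$,
\[
\partial Y\le4\chi^4\int\dd k\,|\hat g|^5\le4\eta Y+C\chi^4\xi_{r/Q}^{-d}\le4\eta Y+C\chi^{4-d/2+\eta}.
\]
As $\partial\chi\ge\chi/2$, this gives $\dd Y/\dd\chi\le8\eta Y/\chi+C\chi^{3-d/2+\eta}$.

For $q=3$, we have $d\ge7$, and hence $Y\le C\chi^{1/2+\eta}$. For $q=2$, we have $d\ge5$ and $Y\le C\chi^{3/2+\eta}$; then $\int\dd k\,|\hat G|^3\le(G^{*2}(o)Y)^{1/2}\le CY^{1/2}$ by \eqref{diagram}. In both cases,
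\[
\int\dd k\,|\hat G_u|^{q+1}\le C\chi_u^{4/5}.
\]
Now we use $\frac{\dd}{\dd u}G_u^{*q}\le qw_uG_u^{*(q+1)}*U_u$. For a fixed large $r_1$,
\begin{align*}
\eps_r&\le(G_{r_1}^{*q}*U_r)(o)+q\int_{r_1}^rw_u\,(G_u^{*(q+1)}*U_u*U_r)(o)\,\dd u\\
&\le Cr^{-d}+C\int_{r_1}^r\bigl(u^{-\alpha/5}\wedge u^{q\alpha}r^{-d}\bigr)\frac{\dd u}u .
\end{align*}
Here we have bounded the convolution both by $\int\dd k\,|\hat G_u|^{q+1}$ and by $\chi_u^{q+1}\|U_r\|_\infty$. Splitting the integral at $u^\alpha=r^{5d/(5q+1)}$ completes the proof.
\end{proof}

\subsection{Derivation of the asymptotics of $G_{\pc}$}\label{sec:asy}

We assume (i) or (iv), so that $\eps_r$ decays polynomially. The coefficient of $\Sigma_r$ in \eqref{Sigma} is then integrable, and therefore
\begin{equation}\label{SigmaV}
\Sigma_r\asymp V_r\asymp\begin{cases}r^{2-\alpha}&[\alpha<2],\\ \log r&[\alpha=2],\\1&[\alpha>2].\end{cases}
\end{equation}
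We insert this into \eqref{Sigma} and integrate once more. Together with \eqref{chiint}, this shows that there are $\rho>0$ and $\Delta\in\mathbb R$ such that
\begin{equation}\label{rho}
\eps_r=O(r^{-\rho}),\qquad\frac1{\chi_r}=\kappa_r\bigl(1+O(r^{-\rho})\bigr),\qquad\Sigma_r=V_r\bigl(1+O(r^{-\rho})\bigr)+\Delta,
\end{equation}
where $\Delta=0$ for $\alpha<2$. Notice that $\Delta>-\sum_xx_1^2J(x)$. This is trivial for $\alpha\le2$, and it follows from $\Sigma_r\asymp1$ for $\alpha>2$. Multiplying $J$ by a suitable positive constant on a large ball, we therefore obtain an $\alpha$-kernel $W$ such that
\begin{equation}\label{W}
W-J\text{ has finite support},\qquad\sum_xx_1^2\bigl(W(x)-J(x)\bigr)=\Delta .
\end{equation}
The walk with jump rates $W$ describes the critical model up to a polynomially small error.

\begin{proposition}\label{prop:asy}
There is a $\mu>0$ such that $G_{\pc}(x)=S^W(x)+O(|x|^{\ba-d-\mu})$.
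\end{proposition}

\begin{proof}
Fix $\delta>0$ so small that $4\delta\le\rho(1-\delta)/\alpha$ and $6\delta\le d/\ba-q$, and let $\eta=\delta\ba/(4d)$. For a large number $n$, which will be $|x|$, we let $N=n^{\ba}$. We define two truncation scales $s<t$ and two times $T<T'$ by
\[
s^\alpha=N^{1-\delta},\qquad t^\alpha=N^{1+\delta},\qquad T=N^{1-\eta},\qquad T'=N^{1+\delta/2}.
\]
Let $a=(d-\ba)(1-\eta)$. By these choices and \eqref{SigmaV},
\begin{equation}\label{scales}
s^{-\rho}\le N^{-4\delta},\qquad\xi_s^2\le Cn^{2(1-\delta)}\log n,\qquad
n^{\ba-d}\le T^{1-d/\ba}=n^{-a}\le n^{\ba-d}N^{\delta/4}.
\end{equation}
We call a quantity \emph{negligible} if it is $O(n^{-j})$ for every $j$. We write $\Phi=\Phi_W$.

\medskip\noindent\emph{Step 1: The random walk built from $G_s$.}
Let $K=J_t-J_s$. By \eqref{rho} and \eqref{scales},
\[
m\equiv\frac1{\chi_s}-\|K\|_1=\kappa_t+O(s^{-\alpha}N^{-4\delta})\asymp t^{-\alpha}.
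\]
In particular $m>0$, so Lemma~\ref{lem:sandwich} applies. Let $\nu=K*g_s$ and
\[
\Psi(k)=\frac1{\chi_s}-\hat K(k)\hat g_s(k)=m+\Phi_\nu(k).
\]
The Fourier transform of $\bar G$ is $\hat g_s/\Psi$. Hence $\|\bar G\|_1=1/m$ and
\begin{equation}\label{H}
\bar G=\int_0^\infty H_u\,\dd u,\qquad H_u\equiv e^{-um}\,g_s*P_u^\nu,\qquad\hat H_u=\hat g_se^{-u\Psi}.
\end{equation}

Let $|k|\le c_1/\xi_s$, with $c_1$ small. By \eqref{Sigma}, \eqref{W} and $s\le C\xi_s$,
\begin{align*}
1/\hat G_s(k)&=1/\chi_s+\tfrac12\Sigma_s|k|^2+O(V_s\xi_s^2|k|^4),\\
\Phi_{J_s}(k)+\Phi_{W-J}(k)&=\tfrac12(V_s+\Delta)|k|^2+O(V_s\xi_s^2|k|^4).
\end{align*}
We also have $V_s|k|^2\le C\Phi_{J_s}(k)\le C\Phi(k)$ and $\Phi_{J_s}+\Phi_K+\Phi_{W-J}=\Phi+O(\kappa_t)$. Since $\Psi=\hat g_s\,(1/\hat G_s-\|K\|_1+\Phi_K)$, the last equation in \eqref{rho} yields
\begin{equation}\label{Psi}
\Psi(k)=\Phi(k)\bigl(1+O(N^{-4\delta}+\xi_s^2|k|^2)\bigr)+O(t^{-\alpha})\qquad[|k|\le c_1/\xi_s].
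\end{equation}
We fix $c_1$ so that the relative error here is at most $\frac12$. Because $\Psi\ge m\ge ct^{-\alpha}$, it follows that $\Psi\ge c\Phi\ge c|k|^{\ba}$ in this region.

For $|k|>c_1/\xi_s$, Proposition~\ref{prop:spread}(ii) gives $\Psi\ge c_2/\chi_s\ge cN^{\delta-1}$. By \eqref{scales}, also $\Phi\ge cN^{\delta-1}/\log n$. These frequencies therefore make a negligible contribution to the integrals of $H_u$ and $P_u^W$ over $u\ge T$.

\medskip\noindent\emph{Step 2: Estimates on $\bar G$.}
We begin with long times. By Step 1,
\begin{equation}\label{long}
\int_{T}^\infty\|H_u\|_\infty\dd u\le Cn^{-a},\qquad
\int_{T'}^\infty\|H_u\|_\infty\dd u\le C(T')^{1-d/\ba}\le Cn^{\ba-d}N^{-\delta/2}.
\end{equation}
For $|k|\le c_1/\xi_s$, \eqref{Psi} implies that
\[
|\hat H_u(k)-e^{-u\Phi(k)}|\le Ce^{-cu|k|^{\ba}}\bigl(N^{-4\delta}+\xi_s^2|k|^2+ut^{-\alpha}\bigr).
\]
We integrate over $k$ and over $u\ge T$, using $d>2\ba$ and \eqref{scales}, and get
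\begin{equation}\label{longdiff}
\int_T^\infty\|H_u-P_u^W\|_\infty\dd u\le Cn^{-a}\bigl(N^{-4\delta}+\xi_s^2T^{-2/\ba}+Tt^{-\alpha}\bigr)\le Cn^{\ba-d}N^{-\delta/4}.
\end{equation}

For short times, we use Lemma~\ref{lem:jump} with $R=n/(\log n)^2$. By \eqref{scales} and the moment bounds in Proposition~\ref{prop:spread}(i), $\sum_{|z|>R/2}g_s(z)$ is negligible. Since $K\le J$, it follows that $\sup_{|y|>R}\nu(y)\le CR^{-d-\alpha}$. Moreover, $\|K\|_1\xi_s^2\le CV_s$ and $s\le R$, so that
\[
\sum_y\Bigl(1\wedge\frac{|y|}R\Bigr)^2\nu(y)\le2\sum_y\Bigl(1\wedge\frac{|y|}R\Bigr)^2J(y)+\frac{CV_s}{R^2}\le\frac{C\log R}{R^{\ba}}\le\frac1T .
\]
Hence, for $u\le T$ and $|y|\ge n/20$, $P_u^\nu(y)$ is at most $CuR^{-d-\alpha}$ plus a negligible term. The same holds for $H_u(y)$ if $|y|\ge n/9$, by the tail bound on $g_s$. Using \eqref{HK} for $P^W_u$, we conclude that
\begin{equation}\label{short}
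\int_0^T\bigl(H_u(y)+P_u^W(y)\bigr)\dd u\le CT^2R^{-d-\ba}\le Cn^{\ba-d}N^{-\eta}\qquad[|y|\ge n/9].
\end{equation}
From \eqref{long}--\eqref{short}, we obtain
\begin{equation}\label{Gbar}
\bar G(y)\le Cn^{-a},\qquad\bar G(y)=S^W(y)+O(n^{\ba-d}N^{-\eta})\qquad[|y|\ge n/9].
\end{equation}

\medskip\noindent\emph{Step 3: Asymptotics of $G_t$.}
Let $|x|=n$. We bound the error in Lemma~\ref{lem:sandwich}. If three vectors sum to $x$, then one of them has length at least $n/3$. Hence
\[
(\bar G*\Pi*\bar G)(x)\le Cn^{-a}\|\bar G\|_1\|\Pi\|_1+\|\bar G\|_1^2\sup_{|y|\ge n/3}\Pi(y).
\]
We have $\|\bar G\|_1\le CN^{1+\delta}$ and $\|\Pi\|_1=\int_s^tw_r\eps_r\dd r\le CN^{-1-3\delta}$. So the first term is at most $Cn^{\ba-d}N^{-\delta}$.

The second term vanishes except for percolation. In that case $\Pi(y)\le\bar G(y)\,(\bar G*K*\bar G)(y)$, by \eqref{Pi} and $G_r\le\bar G$. The same splitting gives, for $|y|\ge n/3$,
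\[
(\bar G*K*\bar G)(y)\le Cn^{-a}\|\bar G\|_1\|K\|_1+C\|\bar G\|_1^2n^{-d-\alpha}\le CN^{2\delta}n^{-a}.
\]
The second term is thus at most
\[
CN^{2+4\delta}n^{-2a}\le Cn^{\ba-d}N^{3-d/\ba+5\delta}\le Cn^{\ba-d}N^{-\delta}.
\]
Writing $t=t(n)$, we have proved that, for $|x|=n\ge n_0$,
\begin{equation}\label{Gt}
G_{t(n)}(x)\le Cn^{-a},\qquad G_{t(n)}(x)=S^W(x)+O(n^{\ba-d}N^{-\eta}).
\end{equation}

\medskip\noindent\emph{Step 4: Removal of the truncation.}
Let $B_r=\sup_x\langle x\rangle^aG_r(x)$. It is finite, because $G_r$ has finite moments, and it is nondecreasing in $r$. Given $r\ge t(n_0)$, define $n=n(r)$ by $t(n)=r$, and let $N=N(r)$, $T'$ and $H_u$ be as above. Let
\[
f_1=G_r\wedge\int_0^{T'}H_u\dd u,\qquad f_2=G_r-f_1 .
\]
Since $G_r\le\bar G$, \eqref{H} and \eqref{long} give $\|f_1\|_1\le T'$ and $\|f_2\|_\infty\le Cn^{\ba-d}N^{-\delta/2}$.

We have $U_r*\langle\cdot\rangle^{-a}\le C\langle\cdot\rangle^{-a}$, because $0<a<d$ and $U_r\le Cr^{-d}\mathbf 1_{\{|x|\le Cr\}}$. In the convolution of $f_1$ with $U_r*f_1$ at $x$, one of the two arguments has length at least $|x|/2$. Therefore $(f_1*U_r*f_1)(x)\le CT'B_r\langle x\rangle^{-a}$. By Lemma~\ref{lem:diff} and $w_r\le Cr^{-1}N^{-1-\delta}$,
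\begin{equation}\label{dG}
\dot G_r(x)\le w_r\bigl[(f_1*U_r*f_1)(x)+2\chi_r\|f_2\|_\infty\bigr]\le\frac{C(B_r+1)}{rN(r)^{\delta/2}}\langle x\rangle^{-a}\qquad[|x|\le n(r)].
\end{equation}
For each $x$, we integrate \eqref{dG} from $t(|x|\vee n_0)$. Below that scale, we use \eqref{Gt} and monotonicity; the finitely many $x$ with $|x|<n_0$ only affect the constant. This yields
\[
B_r\le C+C\int_{t(n_0)}^r\frac{B_u+1}{N(u)^{\delta/2}}\frac{\dd u}u .
\]
Since $N(u)=u^{\alpha/(1+\delta)}$, Gronwall's inequality shows that $B_r$ is bounded. Finally, let $|x|=n$ and integrate \eqref{dG} from $t(n)$ to $\infty$. As $G_r\uparrow G_{\pc}$,
\[
0\le G_{\pc}(x)-G_{t(n)}(x)\le Cn^{-a}N^{-\delta/2}\le Cn^{\ba-d}N^{-\delta/4}.
\]
Together with \eqref{Gt}, this proves the proposition with $\mu=\ba\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Condition (ii) implies (iv) by Proposition~\ref{prop:highd} below. Condition (iii) implies (iv) by \eqref{IR}, Parseval's identity and monotone convergence, since $d>2\ba$. So Proposition~\ref{prop:asy} applies in every case, and it remains to compare $S^W$ with $S_1$. By \eqref{param} and \eqref{W},
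\[
W(x)-\pc D(x)=O(|x|^{-2d-2\alpha})\qquad[x\ne o].
\]

If $\alpha<2$, this gives $\Phi_W=\Phi_{\pc D}(1+O(|k|^\zeta))$ for some $\zeta>0$. Proposition~\ref{prop:RW}(i) and $S^{\pc D}=S_1/\pc$ yield \eqref{mainasy} with $A=\pc$.

If $\alpha=2$, then $\sigma_W^2(n)=\pc\sigma_D^2(n)+O(1)$. We apply Proposition~\ref{prop:RW}(ii) to both $W$ and $D$, and again obtain \eqref{mainasy} with $A=\pc$.

If $\alpha>2$, then $\sum_xx_1^2W(x)=\Sigma_\infty\equiv\lim_r\Sigma_r\in(0,\infty)$ by \eqref{rho} and \eqref{W}. Hence $\Phi_W=\frac12\Sigma_\infty|k|^2(1+O(|k|^\zeta))$ for some $\zeta>0$. Proposition~\ref{prop:RW}(i) and \eqref{Dhat} yield \eqref{mainasy} with $A=d\Sigma_\infty/\sigma^2$, which is \eqref{A}.

The explicit formulas follow from Proposition~\ref{prop:RW} applied to $D$.
\end{proof}

\appendix
\section{Verification of \eqref{diagram} in high dimensions}

For nearest-neighbor models, it is well known from the lace expansion that \eqref{diagram} holds for large $d$ (see \cite{HHS}). We need a threshold that does not depend on the coupling, and we obtain one directly from Lemma~\ref{lem:diff}. All constants in this appendix are absolute.

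\begin{proposition}\label{prop:highd}
There is a $d_0$ such that, for $d\ge d_0$ and each of the three models, every coupling $J$ that satisfies \eqref{critical} has $G_J^{*q}(o)<\infty$.
\end{proposition}

\begin{proof}
Let $U=J/\|J\|_1$ and $\beta=\int\dd k\,\hat U^2(1-\hat U)^{-24}$.

\medskip\noindent\emph{Step 1: $\beta\to0$ as $d\to\infty$, uniformly in $U$.}
By Fatou's lemma, $\beta\le C\sum_{j\ge2}j^{23}U^{*j}(o)$. By symmetry, $U^{*j}(o)\le\|U\|_\infty\le1/(2d)$. It therefore suffices to show that $U^{*j}(o)\le Cj^{-25}$ for $d\ge50$.

Each step of the $U$-walk is a uniformly random signed permutation of a nonzero vector. In each step, we mark the image of one nonzero coordinate. The marks are independent and uniform on $\{1,\dots,d\}$. Let $N_i$ be the number of marks equal to $i$ among $j$ steps. Given everything except the signs, the coordinates of the endpoint are independent. By Erd\H os's inequality \cite{Erdos}, a sum of $l$ nonzero numbers with independent uniform signs vanishes with probability at most $\binom l{\lfloor l/2\rfloor}2^{-l}\le(1+l)^{-1/2}$. Hence $U^{*j}(o)\le\mathbb E\prod_i(1+N_i)^{-1/2}$.

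Divide the coordinates into 50 groups of size at least $d/100$. Outside an event of probability $Ce^{-cj}$, each group receives at least $j/200$ marks. Within each group, $\prod_i(1+N_i)\ge1+\sum_iN_i$. The required bound follows.

\medskip\noindent\emph{Step 2: Bounds on $\hat g$ under a bootstrap hypothesis.}
Consider the path $tU$ for $0\le t<\|J\|_1$. Then \eqref{flow} and \eqref{y} hold with $w=1$ and $\partial=\dd/\dd\tau$, where $\tau=\int_0^t\chi_u\dd u$. Let $b_t=\|G_t^{*4}*U\|_\infty$. It is continuous and nondecreasing, and $\eps\le b$ because $G\ge\delta_o$. Suppose that $b_t\le10^{-4}$. By \eqref{flow}, we then have $t\le2$ and $e^{\tau/2}\le\chi\le e^\tau$.

Fix $k$ with $\theta\equiv1-\hat U(k)>0$. Let
\[
f(x)=1-\cos(k\cdot x),\qquad\psi=1-\hat g(k)=\sum_xf(x)g(x),\qquad I=\int_0^\tau\psi\,\dd\tau' .
\]
We use the inequality $f(x+y+z)\le3(f(x)+f(y)+f(z))$. Since $e\le g*\Pi*g$, it gives $\sum fe\le6b\psi+3\sum f\Pi$. The last sum vanishes except for percolation. In that case, Lemma~\ref{lem:diff} gives
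\[
fG_t\le3\int_0^t\bigl[2(fG_u)*U*G_u+(fU)*G_u*G_u\bigr]\dd u .
\]
Summing this against $G_t*U*G_t$ yields $\sum f\Pi\le6bI+6b\theta$. By \eqref{flow}, as long as $\psi\le\frac12$,
\[
\partial\psi\ge\hat g\psi+\hat g^2\theta-\sum fe\ge\tfrac13\psi+\tfrac15\theta-\tfrac1{48}I .
\]
Thus $\partial(4\psi-I)\ge\frac1{12}(4\psi-I)$, and so $I\le4\psi$. It follows that $\partial\psi\ge\frac14\psi+\frac15\theta$. Therefore $\psi$ reaches $\frac12$ before $\tau$ exceeds $4\log(3/\theta)$.

From then on, \eqref{y} shows that $y=|\hat g(k)|$ stays at most $\frac12$ and obeys $\partial y\le-y/2+2b$. So $y\le\frac1{20}$ after a further time $C$. Since $\chi\le e^\tau$, we conclude that
\begin{equation}\label{hd}
|\hat g(k)|>\tfrac1{20}\quad\Longrightarrow\quad\chi\le C\bigl(1-\hat U(k)\bigr)^{-4}.
\end{equation}

\medskip\noindent\emph{Step 3: Closing the bootstrap.}
Let $Y=(G^{*6}*U*U)(o)=\int\dd k\,\hat G^6\hat U^2$. By $E\ge0$ and \eqref{hd},
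\[
\partial Y\le6\chi^6\int\dd k\,|\hat g|^7\hat U^2\le\tfrac3{10}Y+C\beta .
\]
Initially $Y=\int\dd k\,\hat U^2\le C\beta$. Hence $Y\le C\beta e^{3\tau/10}\le C\beta\chi^{3/5}$. By H\"older's inequality,
\[
\dot b\le4\int\dd k\,|\hat G|^5\hat U^2\le4Y^{5/6}\Bigl(\int\dd k\,\hat U^2\Bigr)^{1/6}\le C\beta\chi^{1/2}.
\]
Since $\dot\chi\ge\chi^2/2$, integration gives $b_t\le1/(2d)+C\beta$. By Step 1, this is less than $\frac12\cdot10^{-4}$ for $d\ge d_0$. By continuity, $b_t\le10^{-4}$ for all $t<\|J\|_1$.

Finally, $\frac{\dd}{\dd t}G_t^{*q}(o)\le q(G_t^{*(q+1)}*U)(o)\le qb_t$ and $t\le2$. So $G_t^{*q}(o)\le2$ for all $t<\|J\|_1$, and monotone convergence completes the proof.
\end{proof}

\end{document}
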